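\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\opH}{\mathcal{H}}
\newcommand{\opK}{\mathcal{K}}
\newcommand{\opC}{\mathcal{C}}
\newcommand{\opB}{\mathcal{B}}
\newcommand{\en}{\mathbf{e}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral multipliers on solvable Lie groups]{Differentiable and quasi-analytic spectral multipliers on solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sub-Laplacians on Lie groups of exponential growth are known to behave in two opposite ways: either finitely many derivatives make a compactly supported function an $L^p$ spectral multiplier, or all $L^p$ multipliers are holomorphic near some point. We prove that the first behaviour occurs for every sub-Laplacian on every connected solvable Lie group that satisfies a simple condition on its roots. This covers all metabelian groups and all Heintze groups. We then show that there is a third behaviour. On an extension of the $ax+b$ group by $\RR^4$ we exhibit a Laplacian which has real $L^p$ spectrum, but whose $L^p$ multipliers, for $p\neq2$, all lie in Denjoy's quasi-analytic class. In particular it has no nonzero multiplier of compact support.
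\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with a right Haar measure, and let $X_0,\dots,X_d$ be left-invariant vector fields generating its Lie algebra $\lie g$. We consider the sub-Laplacian
\[
\opL=-\sum_{j=0}^d X_j^2
\]
as a nonnegative self-adjoint operator on $L^2(G)$. The basic example with exponential growth is $-\partial_u^2-e^{2u}\Delta_x$ on the $ax+b$ group. In that case Hebisch and Steger \cite{HS} treated two classes of singular integrals, the Riesz transforms $X_j\opL^{-1/2}$ and the functions $F(\opL)$. Martini \cite{M} completed the $L^p$ theory of the first class and asked how far it extends to other solvable groups. Answers are given in \cite{MP,LiM}; see also \cite{CJLL} for $p\le2$ on arbitrary complete manifolds. Here we study the same question for the second class.

A bounded continuous function $F$ on $[0,\infty)$ is an \emph{$L^p$ multiplier} if
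\[
\|F\|_{M_p}:=\|F(\opL)\|_{L^p\to L^p}<\infty .
\]
Let $p\ne2$. One says that $\opL$ has a \emph{differentiable} $L^p$ functional calculus if, for some $M$, every $F\in C_c^M(\RR_+)$ is an $L^p$ multiplier. One says that $\opL$ is of \emph{holomorphic $L^p$ type} if all $L^p$ multipliers vanishing at infinity extend holomorphically to a fixed complex neighbourhood of some non-isolated point of the $L^2$ spectrum.

On groups of polynomial growth the calculus is differentiable \cite{Al}. On noncompact symmetric spaces the Laplacian is of holomorphic type \cite{CS}. Solvable groups of exponential growth show both behaviours. A differentiable calculus is known for the distinguished Laplacian on Iwasawa groups \cite{He1,CGHM} and for several other families \cite{He2,He3,He4,Gn,HS,MOV}. On the other hand, Christ and M\"uller \cite{CM} found a sub-Laplacian of holomorphic type on a four-dimensional solvable group, and many more were found in \cite{LM,HLM}. We refer to \cite{Mu} for a survey.

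This raises two questions. The positive results just quoted concern generators adapted to a semidirect product structure. On which groups do \emph{all} sub-Laplacians have a differentiable calculus? And is every sub-Laplacian of one of the two types?

For the first question, let $\lie g$ be solvable and let $\lie c$ be a Cartan subalgebra. For $\alpha\in\lie c^*$, let $\lie g_\alpha$ be the intersection of $\lie g$ with the sum of the generalised root spaces of $\lie g_\CC$ whose roots have real part $\alpha$. Our hypothesis is
\begin{equation}\label{eq:C}\tag{C}
[\lie g_\alpha,\lie g_\beta]=0\qquad\text{whenever $\alpha,\beta\neq0$ and $\beta\notin\RR_+\alpha$.}
\end{equation}
We write $\|F\|_{(M)}=\max_{j\le M}\sup_{E\ge0}(1+E)^M|F^{(j)}(E)|$.

\begin{thm}\label{thm:diff}
Let $G$ be a connected solvable Lie group satisfying \eqref{eq:C}, and let $\opL$ be any sub-Laplacian on $G$. There are $C$ and $M$ such that, whenever $\|F\|_{(M)}<\infty$, the convolution kernel of $F(\opL)$ satisfies
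\[
\|k_{F(\opL)}\|_{L^1(G)}\le C\|F\|_{(M)} .
\]
In particular, $\opL$ has a differentiable $L^p$ functional calculus for all $p\in[1,\infty]$.
\end{thm}

Condition \eqref{eq:C} holds for every metabelian group, since $\lie g_\alpha\subseteq[\lie g,\lie g]$ for $\alpha\ne0$. It also holds for every Heintze group, that is, for $N\rtimes\RR$ with $N$ nilpotent and $\RR$ acting by a derivation whose eigenvalues have positive real parts. These include the $ax+b$ groups, the Damek--Ricci spaces and the groups of \cite{MOV,MP}. The condition passes to direct products. The action need not be diagonalisable, and the generators are arbitrary. For the operators they cover, several of the works above give finer information, such as explicit values of $M$ or singular multipliers; we do not recover that.

The second question has a negative answer.

\begin{thm}\label{thm:qa}
Let $G$ be the simply connected Lie group whose Lie algebra has a basis $X_0,\dots,X_5$ with nonzero brackets
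\begin{equation}\label{eq:brackets}
[X_0,X_1]=X_1,\qquad [X_0,X_2]=-X_2,\qquad [X_1,X_2]=[X_0,X_3]=X_4,
\end{equation}
and let $\opL=-\sum_{j=0}^5X_j^2$. Let $p\in[1,\infty]$, $p\neq2$.
\begin{enumerate}[label=(\roman*)]
\item\label{en:qa} Every $L^p$ multiplier $F$ is smooth on $\RR_+$, and for each compact interval $J\subset\RR_+$ there is $C$ such that
\begin{equation}\label{eq:denjoy}
\sup_J|F^{(n)}|\le C^n\,n!\,(\log n)^n\qquad(n\ge2).
\end{equation}
In particular, an $L^p$ multiplier that vanishes on an interval is identically zero.
\item\label{en:growth} For every $a>0$ there are $c,C>0$ such that, for large $t$,
\[
\exp\Big(\frac{c\,t}{\log t}\Big)\le\big\|\exp(it\,e^{-a\opL})\big\|_{L^p\to L^p}\le\exp\Big(\frac{C\,t\log\log t}{\log t}\Big).
\]
\item\label{en:spec} The resolvent $(\opL-z)^{-1}$ is bounded on $L^p(G)$ for all $z\in\CC\setminus[0,\infty)$.
\end{enumerate}
Hence $\opL$ neither has a differentiable $L^p$ functional calculus nor is of holomorphic $L^p$ type.
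\end{thm}

To our knowledge this is the first sub-Laplacian on a Lie group shown to be of neither type. The group is unimodular and completely solvable, and $\opL$ is the Laplace--Beltrami operator of a left-invariant metric.

The known solvable examples of holomorphic type live on groups whose algebra $L^1(G)$ is not symmetric. One might therefore expect symmetry to guarantee a differentiable calculus. By a theorem of Poguntke \cite{Po}, an exponential solvable group has a symmetric algebra if each $\ell\in\lie g^*$ vanishes on the last term of the lower central series of $\lie g(\ell)+[\lie g,\lie g]$, where $\lie g(\ell)$ is the stabiliser of $\ell$. For \eqref{eq:brackets} this subalgebra is nilpotent unless $\ell$ vanishes on $[\lie g,\lie g]$, so $L^1(G)$ is symmetric. Thus symmetry does not guarantee even one nonzero multiplier of compact support. Our proofs do not use Poguntke's theorem.

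\subsection*{Proof strategy}
As in \cite{CGT}, we write functions of $\opL$ as superpositions of waves (Section \ref{s:waves}). For Theorem \ref{thm:diff} we show in Section \ref{s:poly} that waves grow polynomially in $L^1(G)$. The initial datum is split into Littlewood--Paley pieces along the exponentially distorted subgroups, and each piece is estimated in a weighted $L^2$ space. Weighted $L^2$ estimates are a familiar tool in this subject (see, e.g., \cite{He3,He4}). The point here is to find a weight $\omega$ with the following property. At each point, either $|\nabla\omega|$ is at most of order $\omega^{1-\epsilon}$, or the right-invariant derivatives that express the cancellation of the piece are small combinations of left-invariant ones. An energy inequality then suffices, and no formula for the heat kernel is needed.

The group in Theorem \ref{thm:qa} is a semidirect product of $\RR^4$ with the $ax+b$ group. Following \cite{M}, we view $F(\opL)$ as an operator-valued Fourier multiplier on the abelian factor. Its symbol consists of functions of Schr\"odinger operators on the hyperbolic plane. When the frequency $\lambda$ dual to $X_4$ is small, their potentials confine waves to a channel of width about $\log(1/\lambda)$ around a geodesic. In Section \ref{s:packets} we show that wave packets travel along the channel with speed at least $c/\log(1/\lambda)$. Since the Haar measure varies exponentially along the channel, $L^p$ norms grow.

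Without the generator $X_3$ this motion would go on for ever; that is the situation of \cite{CM}. The relation $[X_0,X_3]=X_4$ adds a harmonic potential which stops the motion, but only after a time that is a power of $1/\lambda$. This explains the rate $\exp(ct/\log t)$. As $\int^\infty dt/(t\log t)$ diverges, the rate forces quasi-analyticity (Section \ref{s:qa}). The upper bound in Theorem \ref{thm:qa}\ref{en:growth} is proved in Section \ref{s:upper}, and uses Theorem \ref{thm:diff}.

\subsection*{Some open questions}
We do not obtain a complete classification. Condition \eqref{eq:C} is not necessary for a \emph{single} sub-Laplacian to have a differentiable calculus, as the higher rank examples in \cite{He1,CGHM} show. We do not know if it is necessary when one asks this of all sub-Laplacians on all products of $G$ with a compact group. Theorem \ref{thm:diff} does not treat multipliers singular at the origin, and a Mihlin--H\"ormander theorem under \eqref{eq:C} would be of interest. Finally, we do not know if the factor $\log\log t$ in Theorem \ref{thm:qa}\ref{en:growth} is needed.

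\subsection*{Notation}
We write $A\lesssim B$ for $A\le CB$, where $C$ does not depend on the parameters being varied. The letters $c,C$ denote positive constants that may change from line to line. We set $\RR_+=(0,\infty)$ and $\nabla f=(X_jf)_j$. The Carnot--Carath\'eodory distance of $g$ from the identity is $|g|$, the corresponding balls are $B(T)$, and $\delta$ is the Dirac mass at the identity.

\section{Waves and multipliers}\label{s:waves}

Let $\opC_t=\cos(t\sqrt{1+\opL})$, and let $h_\tau$ be the heat kernel. The following standard facts hold on every connected Lie group (see \cite{VSC}, and \cite{Me} for the third).
\begin{enumerate}[label=(\alph*)]
\item The measure of $B(T)$ grows at most exponentially. Moreover $e^{R|g|}Dh_\tau\in L^1\cap L^2$ for all $R,\tau>0$ and all left-invariant differential operators $D$.
\item\label{en:hypo} For each such $D$ there is $n$ with $\|Df\|_2\lesssim\|(1+\opL)^nf\|_2$.
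\item\label{en:speed} For $t\geq 0$, $\supp\opC_tf\subseteq(\supp f)\,\overline{B(t)}$.
\item\label{en:param} Given $k$, there are $n$ and $f_0,f_1\in C_c^k(B(1))$ with $\delta=(1+\opL)^nf_0+f_1$.
\end{enumerate}
For \ref{en:param}, cut off the kernel of $(1+\opL)^{-n}$, which is smooth away from the identity and of class $C^k$ if $n$ is large.

If $U(t)=\opC_tf$, we set $\en(U)=|\partial_tU|^2+|\nabla U|^2+|U|^2$. We have $\partial_t\en(U)=2\sum_jX_j\Re(\overline{\partial_tU}X_jU)$. Hence, for a nonnegative Lipschitz weight $w$,
\begin{equation}\label{eq:energy}
\frac{d}{dt}\int_G\en(U)\,w\le\int_G\en(U)\,|\nabla w| .
\end{equation}

Extend $F$ to $[-1,\infty)$ with comparable norms, and let $F^\flat(\zeta)=F(\zeta^2-1)$. Fourier inversion gives
\begin{equation}\label{eq:synth}
F(\opL)=\frac1\pi\int_0^\infty\widehat{F^\flat}(t)\,\opC_t\,dt .
\end{equation}
For any $M_0$ we have $\int_0^\infty(1+t)^{M_0}|\widehat{F^\flat}(t)|\,dt\lesssim\|F\|_{(M)}$ when $M$ is large enough. Also, by \ref{en:param},
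\begin{equation}\label{eq:kernel}
k_{F(\opL)}=F(\opL)(1+\opL)^nf_0+F(\opL)f_1 .
\end{equation}
Recall that $\|F\|_{M_p}\le\|k_{F(\opL)}\|_1$ for all $p$.

\begin{lem}\label{lem:gauss}
Let $F(E)=(w-E)^je^{-\mu(w-E)^2}$, where $j\in\{0,1\}$, $\mu\ge1$, and $w$ lies in a fixed bounded set. Then $\|F\|_{M_1}\le C^\mu$.
\end{lem}
\begin{proof}
By submultiplicativity we may assume that $\mu\le2$. The function $\zeta^{2n}F^\flat(\zeta)$ is entire and rapidly decreasing in every horizontal strip, so its Fourier transform decays faster than any exponential. By \ref{en:speed} and the Cauchy--Schwarz inequality, $\|\opC_tf_i\|_1\lesssim e^{Ct}$ for $i=0,1$. Now apply \eqref{eq:synth} and \eqref{eq:kernel}.
\end{proof}

\section{Polynomial growth of waves}\label{s:poly}

Pushing a kernel forward to a quotient group does not increase its $L^1$ norm. So in Theorem \ref{thm:diff} we may assume that $G$ is simply connected. By \eqref{eq:synth} and \eqref{eq:kernel}, the theorem then follows from the next result.

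\begin{prp}\label{prp:waves}
Let $G$ be simply connected and solvable, and assume \eqref{eq:C}. There are $k$ and $M_0$ such that
\[
\|\opC_tf\|_1\lesssim(1+t)^{M_0}\|f\|_{C^k}\qquad(t\ge0,\ f\in C_c^k(B(1))).
\]
\end{prp}

The hypothesis enters only through the following lemma.

\begin{lem}\label{lem:structure}
We have $G=(N_1\times\dots\times N_r)\rtimes H$, where $H$ has polynomial growth and the $N_i$ are simply connected nilpotent normal subgroups. Each Lie algebra $\lie n_i$ has an $H$-invariant grading $\lie n_i=\bigoplus_a\lie n_{i,a}$ indexed by real numbers $a\ge1$. There are continuous homomorphisms $\chi_i:H\to\RR$ and $\nu\ge0$ such that
\begin{equation}\label{eq:Ad}
\|\Ad(h)|_{\lie n_{i,a}}\|\lesssim(1+|h|)^\nu e^{a\chi_i(h)}\qquad(h\in H).
\end{equation}
\end{lem}
\begin{proof}
On each open ray of $\lie c^*$ that contains some $\alpha$ with $\lie g_\alpha\ne0$, let $\alpha_i$ be the smallest such $\alpha$. Put $\lie n_{i,a}=\lie g_{a\alpha_i}$ and $\lie h=\lie g_0$. As $[\lie g_\alpha,\lie g_\beta]\subseteq\lie g_{\alpha+\beta}$, condition \eqref{eq:C} shows that the $\lie n_i$ are commuting, positively graded ideals, complemented by the subalgebra $\lie h$.

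By Lie's theorem, $\lie h$ acts on $(\lie g_\alpha)_\CC$ by triangular matrices. The diagonal entries are characters of $\lie h$ whose real parts restrict to $\alpha$ on $\lie c$. Since $\lie h=\lie c+[\lie h,\lie h]$, a character is determined by this restriction. For $\alpha=0$ it follows that the adjoint action of $\lie h$ has purely imaginary eigenvalues, so $H$ has polynomial growth \cite{Gu}.

Let $d\chi_i$ be the real character extending $\alpha_i$. Then $e^{-a\chi_i(h)}\Ad(h)$ acts on $(\lie n_{i,a})_\CC$ by triangular matrices with diagonal entries of modulus one. A product of $n$ such matrices from a compact set has norm $O(n^\nu)$, and \eqref{eq:Ad} follows.
\end{proof}

We write $g=xh$ with $x=(x_1,\dots,x_r)$. The right Haar measure is $dx\,dh$. The grading defines dilations $x_i\mapsto\sigma\cdot x_i$ of $N_i$, with homogeneous dimension $Q_i$. Fix an integer $m>r\max_iQ_i$.

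\subsection*{Littlewood--Paley pieces}
For $Y\in\lie n_i$, let $\tilde Y$ be the corresponding right-invariant vector field, on $N_i$ or on $G$. Fix a basis $(Y_l)$ of $\lie n_i$ with $Y_l\in\lie n_{i,a_l}$. For a word $\gamma=(l_1,\dots,l_m)$ of length $m$, set $\tilde Y^\gamma=\tilde Y_{l_1}\cdots\tilde Y_{l_m}$ and $[\gamma]=a_{l_1}+\dots+a_{l_m}$.

A \emph{bump of scale $j$} on $N_i$ is a measure supported in $2^j\cdot K$, for a fixed compact set $K$. It is required to have total variation at most $C$ if $j=0$, and density bounded by $C2^{-jQ_i}$ if $j\ge1$.

\begin{lem}\label{lem:LP}
For every $J\ge1$ we can write $\delta=\sum_{j=0}^J\psi_j^i$ on $N_i$, where $\psi_j^i$ is a bump of scale $j$ and, for $j<J$,
\begin{equation}\label{eq:cancel}
\psi_j^i=\sum_\gamma2^{j[\gamma]}\,\tilde Y^\gamma\psi^i_{j,\gamma}
\end{equation}
with bumps $\psi^i_{j,\gamma}$ of scale $j$. The constants do not depend on $J$.
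\end{lem}
\begin{proof}
This is standard (cf.\ \cite[Chapter 1]{FS}). Use exponential coordinates. A test function whose moments vanish up to order $m'$ is a sum of first-order partial derivatives of test functions whose moments vanish up to order $m'-1$. Each partial derivative has the form $\sum_l\tilde Y_l\circ p_l$ with polynomials $p_l$. By iteration, a test function with enough vanishing moments equals $\sum_\gamma\tilde Y^\gamma\theta_\gamma$ with $\theta_\gamma\in C_c^\infty(N_i)$.

Let $\phi_{(\sigma)}$ denote the $L^1$-normalised dilate of $\phi$. Choose $\phi\in C_c^\infty(N_i)$ with integral one and with enough of its other moments equal to zero. Then $\phi_{(1/2)}-\phi$ has the above form, and
\[
\phi_{(2^{j-1})}-\phi_{(2^j)}=\sum_\gamma2^{j[\gamma]}\tilde Y^\gamma(\theta_\gamma)_{(2^j)}\qquad(j\in\mathbb Z).
\]
For $0<j<J$ let $\psi_j^i$ be this function, and let $\psi_J^i=\phi_{(2^{J-1})}$. Finally let $\psi_0^i=\delta-\phi$. This is the sum of the displayed functions over $j\le0$, so we can take $\psi^i_{0,\gamma}=\sum_{j\le0}2^{j[\gamma]}(\theta_\gamma)_{(2^j)}$.
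\end{proof}

\subsection*{The weights}
Let $\varrho_i$ be a function on $N_i\times\RR^2$ that is smooth and positive off the origin and homogeneous of degree one under $(x_i,v,w)\mapsto(\sigma\cdot x_i,\sigma v,\sigma w)$. We normalise it so that $\varrho_i\ge\max\{|v|,|w|\}$. Given $i$ and $j\ge0$, define functions of $g=xh$ by
\begin{equation}\label{eq:weight}
v=2^{-j}e^{\chi_i(h)},\qquad \omega=\varrho_i(2^{-j}\cdot x_i,\,v,\,1).
\end{equation}
Let $\bar a$ be the largest of the $a_l$, and let $\epsilon=1/(2\bar a)$.

\begin{lem}\label{lem:weight}
Let $T\ge1$, and consider points $g=xh$ with $|h|\lesssim T$.
\begin{enumerate}[label=(\roman*)]
\item\label{en:w1} We have $|\nabla\omega|\lesssim T^\nu v$.
\item\label{en:w2} If $v>\omega^{1-\epsilon}$ at $g$, then for every smooth $U$
\[
2^{j[\gamma]}\,|\tilde Y^\gamma U(g)|\lesssim T^{m\nu}\,\omega(g)^{-m/2}\sum_D|DU(g)|,
\]
where $D$ runs through a fixed finite set of left-invariant differential operators.
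\end{enumerate}
\end{lem}
\begin{proof}
The left-invariant field of an element of $\lie h$ acts only on $h$, and contributes $O(v)$ to $\nabla\omega$. That of an element of $\lie n_{i'}$, $i'\neq i$, annihilates $\omega$. That of $Y\in\lie n_{i,a}$ acts on $x_i$ as the left-invariant field $\Ad(h)Y$ of $N_i$. Derivatives of $\varrho_i$ along $\lie n_{i,a}$ are homogeneous of degree $1-a$, so \eqref{eq:Ad} gives
\[
|Y\omega|\lesssim T^\nu v^a\omega^{1-a}\le T^\nu v .
\]
This proves \ref{en:w1}.

For \ref{en:w2}, let $Y\in\lie n_{i,a}$. We have $\Ad(g^{-1})Y=\Ad(h^{-1})\Ad(x_i^{-1})Y$. The component of $\Ad(x_i^{-1})Y$ in $\lie n_{i,b}$ vanishes for $b<a$. For $b\ge a$ it is homogeneous of degree $b-a$ in $x_i$, so it is $O((2^j\omega)^{b-a})$. Applying \eqref{eq:Ad} to $h^{-1}$, we get
\[
2^{ja}\,|\Ad(g^{-1})Y|\lesssim T^\nu\sum_{b\ge a}\omega^{b-a}v^{-b}\lesssim T^\nu\omega^{-1}(\omega/v)^{\bar a}\le T^\nu\omega^{-1/2}.
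\]
It remains to note that $\tilde Y^\gamma U(g)=Y'_{l_m}\cdots Y'_{l_1}U(g)$, where $Y'_l$ is the left-invariant field of the fixed vector $\Ad(g^{-1})Y_l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:waves}]
By density we may take $f$ smooth, with $\|f\|_{C^k}=1$ for a large $k$. Let $T\ge1$ and $0\le t\le T$. By \ref{en:speed}, all the waves below are supported where $|h|\lesssim T$. Choose an integer $J$ with $1\le J\lesssim T$ such that $e^{\chi_i(h)}\le2^J$ on that set, for all $i$.

By Lemma \ref{lem:LP}, $\opC_tf$ is the sum of $(J+1)^r$ waves
\[
U(t)=\opC_t(\psi*f),\qquad \psi=\psi^1_{j_1}\otimes\dots\otimes\psi^r_{j_r}.
\]
It suffices to prove that $\|U(t)\|_1\lesssim T^C$ for each of them. Put $S=\prod_i2^{-j_iQ_i}$.

Let $\psi'$ be any tensor product of bumps of scales $j_1,\dots,j_r$, and let $f'$ be bounded and supported in $B(1)$. Then $\psi'*f'$ is $O(S\|f'\|_\infty)$, and its support has measure $O(S^{-1})$. Since $\opL$ commutes with convolution on the left, \ref{en:hypo} shows that $U'=\opC_t(\psi'*f)$ satisfies
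\begin{equation}\label{eq:L2}
\|DU'\|_2^2+\|D\partial_tU'\|_2^2\lesssim S
\end{equation}
for all $D$ in any fixed finite set of left-invariant operators, provided $k$ is large enough.

Fix $i$, and let $v$ and $\omega=\omega_i$ be given by \eqref{eq:weight} with $j=j_i$. Set
\[
I(t)=\int_G\en(U)\,\omega^m .
\]
As $\omega\lesssim1$ on the support of $\psi*f$, we have $I(0)\lesssim S$. By \eqref{eq:energy} and Lemma \ref{lem:weight}\ref{en:w1},
\begin{equation}\label{eq:Iprime}
I'(t)\lesssim T^\nu\int_G\en(U)\,\omega^{m-\epsilon}+T^\nu\int_{\{v>\omega^{1-\epsilon}\}}\en(U)\,\omega^m .
\end{equation}
We have $\omega^{m-\epsilon}\le T^{-\nu-1}\omega^m+T^{(\nu+1)m/\epsilon}$. So, by \eqref{eq:L2}, the first term is $O(I(t)/T+T^CS)$.

If $j=J$, then $v\le1\le\omega$ on the support of $U$, and the second term vanishes. If $j<J$, then \eqref{eq:cancel} gives
\[
U=\sum_\gamma2^{j[\gamma]}\tilde Y^\gamma U_\gamma,
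\]
where $U_\gamma$ is obtained from $U$ by replacing $\psi_j^i$ with $\psi^i_{j,\gamma}$. The operators $\tilde Y^\gamma$ commute with $\partial_t$ and $\nabla$. Therefore, where $v>\omega^{1-\epsilon}$, Lemma \ref{lem:weight}\ref{en:w2} yields
\[
\en(U)\,\omega^m\lesssim T^{2m\nu}\sum_{\gamma,D}\big(|DU_\gamma|^2+|D\partial_tU_\gamma|^2\big),
\]
with $D$ in a larger finite set. By \eqref{eq:L2}, the second term in \eqref{eq:Iprime} is $O(T^CS)$.

Thus $I'\lesssim I/T+T^CS$ on $[0,T]$, and Gronwall's lemma gives $I(t)\lesssim T^CS$.

Finally, $\prod_i\omega_i^{m/r}\le\sum_i\omega_i^m$. Since $m/r>Q_i$ and $H$ has polynomial growth,
\[
\|U(t)\|_1^2\le\int_G|U(t)|^2\prod_i\omega_i^{m/r}\cdot\int_{|h|\lesssim T}\prod_i\omega_i^{-m/r}\,dx\,dh\lesssim T^CS\cdot T^CS^{-1}.
\]
This completes the proof. (If $r=0$, the Cauchy--Schwarz inequality on $H$ is all that is needed.)
\end{proof}

\section{Schr\"odinger operators on the $ax+b$ group}\label{s:packets}

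From now on $G$ and $\opL$ are as in Theorem \ref{thm:qa}. The vectors $X_2,\dots,X_5$ span an abelian ideal, and $X_0,X_1$ span the Lie algebra of the $ax+b$ group. Write
\[
g=\exp(y_2X_2+\dots+y_5X_5)\exp(xX_1)\exp(uX_0).
\]
In these coordinates the Haar measure is $dy\,dx\,du$, and
\begin{equation}\label{eq:fields}
\begin{gathered}
X_0=\partial_u,\qquad X_1=e^u\partial_x,\qquad X_2=e^{-u}(\partial_{y_2}+x\partial_{y_4}),\\
X_3=\partial_{y_3}+u\partial_{y_4},\qquad X_4=\partial_{y_4},\qquad X_5=\partial_{y_5}.
\end{gathered}
\end{equation}
The Fourier transform in $y$ turns $\opL$ into the direct integral of the operators
\[
\opH^\xi=-\partial_u^2-e^{2u}\partial_x^2+e^{-2u}(\xi_2+\xi_4x)^2+(\xi_3+\xi_4u)^2+\xi_4^2+\xi_5^2
\]
on $L^2(\RR^2,dx\,du)$. We need the following transference statement, of de Leeuw type.

\begin{lem}\label{lem:transfer}
Let $1<p<\infty$ and let $F$ be an $L^p$ multiplier. For all $\xi\in\RR^4$ and $\sigma\ge0$,
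\[
\|F(\opH^\xi+\sigma)\|_{L^p\to L^p}\le\|F\|_{M_p}.
\]
\end{lem}
\begin{proof}
By changing $\xi_5$ we may assume that $\sigma=0$. The $\opH^\xi$ are Schr\"odinger operators with smooth nonnegative potentials on a complete weighted manifold. They have $C_c^\infty(\RR^2)$ as a common core and depend continuously on $\xi$ there. So $\xi\mapsto F(\opH^\xi)$ is strongly continuous.

For $\alpha,\beta\in C_c^\infty(\RR^2)$, pair $F(\opL)(e^{i\xi\cdot y-\epsilon|y|^2/p}\alpha)$ with $e^{i\xi\cdot y-\epsilon|y|^2/p'}\beta$ and divide by $\int e^{-\epsilon|y|^2}dy$. The result has modulus at most $\|F\|_{M_p}\|\alpha\|_p\|\beta\|_{p'}$. By Plancherel's theorem it tends to $\langle F(\opH^\xi)\alpha,\beta\rangle$ as $\epsilon\to0$.
\end{proof}

The next result is the source of all our lower bounds. Norms and measures in its statement refer to $dx\,du$.

\begin{prp}\label{prp:packet}
Let $E_0>0$ and $2<p<\infty$. For large $T$, let $\lambda=T^{-2}$ and $\opH=\opH^{(0,0,\lambda,0)}$. There are $E_1\in[E_0/2,2E_0]$, a function $\alpha$ and a set $\Gamma\subset\RR^2$ such that
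\[
\|\alpha\|_2=1,\qquad\|\alpha\|_p\lesssim1,\qquad\|(\opH-E_1)\alpha\|_2\lesssim T^{-2/3},\qquad|\Gamma|\le e^{-cT/\log T},
\]
and
\[
\|e^{it\opH}\alpha\|_{L^2(\Gamma)}\ge\frac c{\log T}\qquad\text{for all }t\in[T/10,T].
\]
\end{prp}

We pass to Fermi coordinates around the geodesic $x=0$ of the hyperbolic plane:
\[
x=e^s\tanh r,\qquad e^u=e^s/\cosh r .
\]
Then $e^{-u}x=\sinh r$ and $dx\,du=e^s\,dr\,ds$. The metric $du^2+e^{-2u}dx^2$ becomes $dr^2+\cosh^2r\,ds^2$. The map $f\mapsto e^{s/2}f$ is unitary onto $L^2(dr\,ds)$. Computing the quadratic form, we see that it carries $\opH$ to $\opK+\lambda^2(1+u^2)$, where
\[
\opK=-\partial_r^2+\frac{D_s^2+1/4}{\cosh^2r}+\lambda^2\sinh^2r,\qquad D_s=-i\partial_s .
\]
Let $\opK_k$ be the operator on $L^2(\RR_r)$ obtained by replacing $D_s$ with the real number $k$. Put $\Lambda=\log(1/\lambda)$.

\begin{lem}\label{lem:observe}
For small $\lambda$, $E\in[E_0/2,2E_0]$ and $\phi$ in the domain of $\opK_1$,
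\[
\|\phi\|_2^2\lesssim\Lambda\,\|\phi/\cosh r\|_2^2+\Lambda^2\,\|(\opK_1-E)\phi\|_2^2 .
\]
Moreover, $\opK_1$ has an eigenvalue in $[E_0/2,2E_0]$.
\end{lem}
\begin{proof}
Write $\opK_1=-\partial_r^2+V$ and $q=(\opK_1-E)\phi$. There is $C_0$ such that $V\ge E+1$ outside $I=[-\Lambda-C_0,\Lambda+C_0]$, while $\int_IV\lesssim1$. The function $N=(|\phi'|^2+E|\phi|^2)^{1/2}$ satisfies $|N'|\le E^{-1/2}VN+|q|$. The equation also gives
\[
\|N\|_{L^2(-1/2,1/2)}\lesssim\|\phi\|_{L^2(-1,1)}+\|q\|_2 .
\]
By Gronwall's lemma, $\sup_IN\lesssim\|\phi\|_{L^2(-1,1)}+\Lambda^{1/2}\|q\|_2$. This bounds $\int_I|\phi|^2$ as required. From $\int(V-E)|\phi|^2\le\|q\|_2\|\phi\|_2$ we obtain
\[
\int_{\RR\setminus I}|\phi|^2\le E\int_I|\phi|^2+\|q\|_2\|\phi\|_2,
\]
and the inequality follows.

The operator $\opK_1$ has compact resolvent. As $\lambda\to0$, a smooth cutoff of $e^{i\sqrt{E_0}r}$ to $[\Lambda/3,2\Lambda/3]$ is an approximate eigenfunction for $E_0$ with relative error tending to zero. This proves the last assertion.
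\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:packet}]
We use a positive commutator argument in the spirit of Mourre \cite{Mo}. Unlabelled norms in this proof are those of $L^2(dr\,ds)$.

Let $\phi$ be a normalised eigenfunction of $\opK_1$ with eigenvalue $E_1\in[E_0/2,2E_0]$. Fix $b\in C_c^\infty(0,1)$ with $\|b\|_2=1$, and set
\[
\kappa=T^{-2/3},\qquad g_0(r,s)=\kappa^{1/2}e^{is}b(\kappa s)\phi(r),\qquad\alpha=e^{-s/2}g_0,\qquad g_\tau=e^{i\tau\opK}g_0 .
\]
The function $\phi$ is bounded in $H^1(\RR)$, and $g_0$ is supported where $s\geq 0$. Hence $\|\alpha\|_p=\|e^{(1/p-1/2)s}g_0\|_{L^p(dr\,ds)}\lesssim1$.

Since $D_s$ commutes with $\opK$ and $\opK-\opK_1=(D_s^2-1)/\cosh^2r$, we have for all $\tau$
\begin{equation}\label{eq:quasi}
\|(D_s-1)g_\tau\|+\|(D_s^2-1)g_\tau\|+\|(\opK-E_1)g_\tau\|+\|(\opK_1-E_1)g_\tau\|\lesssim\kappa .
\end{equation}

Next we bound some moments, for $0\le\tau\le T$. The first two $k$-derivatives of $\opK_k$ are bounded operators. So Duhamel's formula gives $\|\partial_k^je^{i\tau\opK_k}\|\lesssim T^j(1+|k|)^j$ for $j=1,2$. Also $\|\lambda g_\tau\sinh r\|^2\le\langle\opK g_\tau,g_\tau\rangle\lesssim1$, and $r^2\lesssim\Lambda^2+\lambda|\sinh r|$. Thus
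\begin{equation}\label{eq:moments}
\|s\,g_\tau\|\lesssim T,\qquad\|s^2g_\tau\|\lesssim T^2,\qquad\|r^2g_\tau\|\lesssim\Lambda^2 .
\end{equation}
As $|u|\le|s|+|r|$, it follows that $\|\lambda^2(1+u^2)g_\tau\|\lesssim T^{-2}$. Together with \eqref{eq:quasi}, this gives the bound for $(\opH-E_1)\alpha$. By Duhamel's formula it also gives
\begin{equation}\label{eq:duhamel}
\|e^{s/2}e^{it\opH}\alpha-g_t\|\lesssim T^{-1}\qquad(0\le t\le T).
\end{equation}

Apply Lemma \ref{lem:observe} for each fixed $s$, integrate, and use \eqref{eq:quasi}. Since $\Lambda\kappa\to0$, we find $\|g_\tau/\cosh r\|^2\gtrsim1/\Lambda$. Therefore
\[
\frac d{d\tau}\langle sg_\tau,g_\tau\rangle=-2\Big\langle\frac{D_sg_\tau}{\cosh^2r},g_\tau\Big\rangle=-2\,\|g_\tau/\cosh r\|^2+O(\kappa)\le-\frac c\Lambda .
\]
Initially $\langle sg_0,g_0\rangle\le T^{2/3}$. So there is a number $L$, comparable to $T/\Lambda$, such that $\langle sg_t,g_t\rangle\le-2L$ for all $t\in[T/10,T]$. By \eqref{eq:moments},
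\[
2L\le L+\|sg_t\|\,\|g_t\|_{L^2(s\le-L)}\le L+CT\,\|g_t\|_{L^2(s\le-L)},
\]
whence $\|g_t\|_{L^2(s\le-L)}\gtrsim1/\Lambda$.

Take $\Gamma=\{s\le-L,\ |r|\le T\}$. Its measure with respect to $e^s\,dr\,ds$ is $2Te^{-L}$. By \eqref{eq:moments}, the part of $g_t$ where $|r|>T$ has norm $O(\Lambda^2/T^2)$. Since $\Lambda=2\log T$, the conclusion follows from \eqref{eq:duhamel}.
\end{proof}

By H\"older's inequality, any $L^p$-bounded operator $A$ satisfies
\begin{equation}\label{eq:holder}
\|A\alpha\|_{L^2(\Gamma)}\le|\Gamma|^{1/2-1/p}\|A\alpha\|_p\lesssim e^{-cT/\log T}\,\|A\|_{L^p\to L^p}.
\end{equation}

\section{Quasi-analyticity of the multipliers}\label{s:qa}

As $\opL$ is real and self-adjoint, we have $\|F\|_{M_p}=\|\overline F\|_{M_p}=\|F\|_{M_{p'}}$. By duality and interpolation, it is enough to prove part \ref{en:qa} of Theorem \ref{thm:qa}, and the lower bound in part \ref{en:growth}, for $2<p<\infty$.

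\begin{proof}[Proof of the lower bound in Theorem \ref{thm:qa}\ref{en:growth}]
Let $F(E)=\exp(-i\tau e^{-aE})$ with $\tau$ large. Apply Proposition \ref{prp:packet} with $E_0=1/a$ and $T=a\tau$. The time $t=Te^{-aE_1}$ lies in $[T/10,T]$. For $E\geq0$, Taylor's formula gives
\[
|F(E)-F(E_1)e^{it(E-E_1)}|\lesssim\min\{1,T(E-E_1)^2\}\le T^{1/2}|E-E_1| .
\]
So $F(\opH)\alpha$ differs from a unimodular multiple of $e^{it\opH}\alpha$ by $O(T^{-1/6})$ in $L^2$. Hence $\|F(\opH)\alpha\|_{L^2(\Gamma)}\gtrsim1/\log T$. By \eqref{eq:holder} and Lemma \ref{lem:transfer}, $\|F\|_{M_p}\ge\exp(c\tau/\log\tau)$.
\end{proof}

For part \ref{en:qa} we may assume that $F$ is real and $\|F\|_{M_p}\le1$, so that $|F|\le1$ on the spectrum $[0,\infty)$. Extend $F$ by zero to $\RR$. We measure its regularity by a Gaussian windowed Fourier transform, as in the FBI characterisation of analyticity \cite{Sj}, but with a window adapted to the rate $t/\log t$.

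\begin{lem}\label{lem:FBI}
Let $0<a<b$. There are $\epsilon,c>0$ such that, with $\mu=\mu(t)=\epsilon t/\log t$,
\[
\Big|\int_\RR F(E)\,(w-E)^j\,e^{-\mu(w-E)^2}e^{-itE}\,dE\Big|\lesssim e^{-c\mu}
\]
for $j\in\{0,1\}$, $w\in[a,b]$ and all large $t$.
\end{lem}
\begin{proof}
Let $K(E)=F(E)(w-E)^je^{-\mu(w-E)^2}$, so that the integral is $\hat K(t)$. Apply Proposition \ref{prp:packet} with $E_0=a/8$ and $T=t$; then $E_1\le a/4$. For $E\ge0$, define
\[
R(E)=e^{-\mu(E-E_1)^2}\int_0^{b+1}K(E+\sigma)\,e^{-it\sigma}\,d\sigma .
\]
Lemmas \ref{lem:gauss} and \ref{lem:transfer} give $\|R(\opH)\|_{L^p\to L^p}\le C_1^\mu$, with $C_1$ independent of $\epsilon$.

If $E\le a/2$, then $[E,E+b+1]$ contains $[w-a/2,w+1]$. In this case the integral defining $R$ equals $e^{itE}\hat K(t)+O(e^{-c\mu})$. If $E\ge a/2$, the Gaussian factor in $R$ is at most $e^{-\mu a^2/16}$. Hence, uniformly in $E\ge0$,
\[
R(E)=\hat K(t)\,e^{itE}e^{-\mu(E-E_1)^2}+O(e^{-c\mu}).
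\]
Furthermore,
\[
\|e^{-\mu(\opH-E_1)^2}\alpha-\alpha\|_2\le\mu^{1/2}\|(\opH-E_1)\alpha\|_2\lesssim t^{-1/6}.
\]
Proposition \ref{prp:packet} and \eqref{eq:holder} now yield
\[
\frac{|\hat K(t)|}{\log t}\lesssim\|R(\opH)\alpha\|_{L^2(\Gamma)}+e^{-c\mu}\lesssim C_1^\mu\,e^{-c_1t/\log t}+e^{-c\mu},
\]
where $c_1>0$ does not depend on $\epsilon$. It remains to choose $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qa}\ref{en:qa}]
Choose $a,b$ with $J\subset(a,b)$, let $\mu$ be as in Lemma \ref{lem:FBI}, and put
\[
k_t(y)=e^{-\mu(t)y^2}\,\frac{\sin ty}{\pi y}.
\]
The Fourier transform of $k_t$ is the indicator function of $[-t,t]$ convolved with a Gaussian probability density of variance $2\mu=o(t^2)$. So $F*k_t\to F$ in the sense of distributions as $t\to\infty$. For a large fixed $t_0$ we obtain
\begin{equation}\label{eq:inversion}
F=F*k_{t_0}+\int_{t_0}^\infty\Psi_t\,dt,\qquad\Psi_t=F*\partial_tk_t,
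\end{equation}
where $\pi\,\partial_tk_t(y)=e^{-\mu y^2}(\cos ty-\mu'(t)\,y\sin ty)$.

The functions $F*k_{t_0}$ and $\Psi_t$ are entire, and $|\Psi_t(z)|\lesssim e^{2t|\Im z|}$ for $|\Im z|\le1$. By Lemma \ref{lem:FBI}, $|\Psi_t|\lesssim e^{-ct/\log t}$ on $[a,b]$.

Consider the disc of radius $\eta/\log t$ about a point of $J$. On this disc $|\Psi_t|\lesssim e^{2\eta t/\log t}$, and on its real diameter $|\Psi_t|\lesssim e^{-ct/\log t}$. Apply the two-constants theorem to each half-disc. If $\eta$ is small, we get $|\Psi_t|\lesssim e^{-c't/\log t}$ on the concentric disc of half the radius. By Cauchy's inequalities,
\[
\sup_J|\Psi_t^{(n)}|\lesssim n!\,(C\log t)^n\,e^{-c't/\log t}.
\]
Splitting the integral at $t=n^2$, we see that
\[
\int_{t_0}^\infty(\log t)^ne^{-c't/\log t}\,dt\le(C\log n)^n\qquad(n\ge2).
\]
Now \eqref{eq:denjoy} follows from \eqref{eq:inversion}.

Since $\sum1/(n\log n)=\infty$, the class defined by \eqref{eq:denjoy} is quasi-analytic, by the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{Ho}.
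\end{proof}

\section{Subexponential growth and the $L^p$ spectrum}\label{s:upper}

Fix $a>0$ and let $A=e^{-a\opL}$. It suffices to prove the upper bound in Theorem \ref{thm:qa}\ref{en:growth} for $p=1$. We split according to the frequency $\xi_4$.

Choose $\phi\in C_c^\infty(-2,2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]$. For $0<\epsilon\le1$, let $\Pi_\epsilon=\phi(-iX_4/\epsilon)$. This operator is convolution in the central variable $y_4$ with a Schwartz function at scale $1/\epsilon$. It commutes with $\opL$ and is bounded on $L^1(G)$ uniformly in $\epsilon$.

We use the weight
\[
\omega=(\cosh^4u+x^4+y_2^4+y_3^4+y_4^2+y_5^4)^{1/4}.
\]
It satisfies $\omega^{-8}\in L^1(G)$. By \eqref{eq:fields}, $|\nabla\omega|\lesssim\cosh u\le\omega$, and in particular $\omega\lesssim e^{C|g|}$.

\begin{lem}\label{lem:low}
For $\tau\ge0$ we have $\|e^{i\tau A}\Pi_\epsilon\|_{L^1\to L^1}\lesssim(1+\tau)^M+\epsilon e^{C\tau}$.
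\end{lem}
\begin{proof}
Let $k$ be the kernel of $e^{i\tau A}-1$, and let $\bar k=\int k\,dy_4$. Then $\bar k$ is the analogous kernel on $G/\exp(\RR X_4)$. This quotient is metabelian, so $\|\bar k\|_1\lesssim(1+\tau)^M$ by Theorem \ref{thm:diff}.

The weight $e^{R|g|}$ is submultiplicative, so the exponential series gives $\|e^{R|g|}k\|_1\le e^{C_R\tau}$. As $|y_4|\le\omega^2$, we deduce that $\|y_4k\|_1\lesssim e^{C\tau}$. Finally, translating the kernel of $\Pi_\epsilon$ by $y_4$ changes it by $O(\epsilon|y_4|)$ in $L^1(\RR)$. Hence $\|\Pi_\epsilon k\|_1\lesssim\|\bar k\|_1+\epsilon\|y_4k\|_1$.
\end{proof}

\begin{lem}\label{lem:high}
For $t\ge0$ we have $\|(e^{itA}-1)(1-\Pi_\epsilon)\|_{L^1\to L^1}\le e^{C/\epsilon^2}(1+t)^C$.
\end{lem}
\begin{proof}
Let $\tau=a/6$ and $f=(1-\Pi_\epsilon)h_{3\tau}$. We first show that, for any Borel function $\theta$,
\begin{equation}\label{eq:confine}
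\|e^{4|u|}\theta(\opL)f\|_2\le e^{C/\epsilon^2}\sup_{E\ge0}|\theta(E)|e^{-\tau E}.
\end{equation}

On the Fourier side, let $\opB$ and $\opB'$ be the operators of multiplication by
\[
\mathbf 1_{\{|\xi_4|\ge\epsilon\}}\,e^{4|u+\xi_3/\xi_4|}\qquad\text{and}\qquad\mathbf 1_{\{|\xi_4|\ge\epsilon\}}\,e^{4|\xi_3/\xi_4|}.
\]
The operator $\opB$ is an even function of the commuting pair $(X_3,X_4)$. The operator $\opB'$ is the same function of the corresponding right-invariant fields $(\partial_{y_3},\partial_{y_4})$, and it commutes with $\opL$.

Let $|\xi_4|\ge\epsilon$ and $\rho=|u+\xi_3/\xi_4|$. The potential of $\opH^\xi$ is at least $\epsilon^2\rho^2$. We use Davies's perturbation method, truncating $\rho$ to justify the computation. For $0\le\sigma\le\tau$,
\[
\frac d{d\sigma}\log\|e^{4\sigma\rho/\tau}e^{-\sigma\opH^\xi}\beta\|_2\le\sup_{\rho\ge0}\Big(\frac{4\rho}\tau+16-\epsilon^2\rho^2\Big)\le\frac C{\epsilon^2}.
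\]
Thus $\|\opB e^{-\tau\opL}\|_{L^2\to L^2}\le e^{C/\epsilon^2}$, and likewise with $\tau/2$ in place of $\tau$.

As $G$ is unimodular, the inversion $g\mapsto g^{-1}$ is unitary on $L^2(G)$. It fixes $h_\tau$ and exchanges $\opB$ with $\opB'$. Hence
\[
\|\opB'h_\tau\|_2=\|\opB e^{-\tau\opL/2}h_{\tau/2}\|_2\le e^{C/\epsilon^2}.
\]
Since $e^{4|u|}\le\opB\opB'$ where $|\xi_4|\ge\epsilon$, the left-hand side of \eqref{eq:confine} is at most
\[
\|\opB e^{-\tau\opL}\|\;\|\theta(\opL)e^{-\tau\opL}\|\;\|\opB'h_\tau\|_2 .
\]
This proves \eqref{eq:confine}.

Now let $U=\opC_\sigma f$ for $\sigma\ge0$. The estimate \eqref{eq:confine} applies to $U$, $\partial_\sigma U$ and $\opL U$, uniformly in $\sigma$. We also have
\[
\int_G|\nabla U|^2\cosh^8u=\Re\int_G\opL U\,\overline U\cosh^8u+\frac12\int_G|U|^2(\cosh^8u)'' .
\]
It follows that $\int\en(U)\cosh^8u\le e^{C/\epsilon^2}$ for all $\sigma$.

Let $I(\sigma)=\int\en(U)\,\omega^8$. The weighted bounds for the heat kernel give $I(0)\lesssim\epsilon^{-C}$. By \eqref{eq:energy} and H\"older's inequality,
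\[
I'(\sigma)\lesssim\int_G\en(U)\,\omega^7\cosh u\le e^{C/\epsilon^2}I(\sigma)^{7/8}.
\]
(One argues with $\min\{\omega,R\}$ and lets $R\to\infty$.) Therefore
\[
\|\opC_\sigma f\|_1\lesssim I(\sigma)^{1/2}\le e^{C/\epsilon^2}(1+\sigma)^4 .
\]

The kernel of the operator in the statement is $\Theta(\opL)f$, where
\[
\Theta(E)=\big(\exp(ite^{-aE})-1\big)e^{aE/2}.
\]
Each norm $\|\Theta\|_{(M)}$ grows polynomially in $t$, so \eqref{eq:synth} completes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:qa}]
For large $t$, take $\epsilon=t^{-1/4}$. By Lemma \ref{lem:high},
\[
\|e^{itA}(1-\Pi_\epsilon)\|_{L^1\to L^1}\le e^{C\sqrt t}.
\]
Next let $n=\lceil t/(c\log t)\rceil$ and $\tau=t/n\le c\log t$. If $c$ is small, Lemma \ref{lem:low} gives $\|e^{i\tau A}\Pi_{2\epsilon}\|_{L^1\to L^1}\lesssim(\log t)^M$. Since $\Pi_{2\epsilon}\Pi_\epsilon=\Pi_\epsilon$,
\[
\|e^{itA}\Pi_\epsilon\|_{L^1\to L^1}=\|(e^{i\tau A}\Pi_{2\epsilon})^n\,\Pi_\epsilon\|_{L^1\to L^1}\le\exp\Big(\frac{Ct\log\log t}{\log t}\Big).
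\]
This proves the upper bound in \ref{en:growth}.

By complex conjugation the same bound holds for $e^{-itA}$. So $e^{iA}$ and $e^{-iA}$ have spectral radius at most one on $L^1(G)$, and $A=e^{-a\opL}$ has real spectrum there, for every $a>0$.

If $z$ lies in the $L^1$ spectrum of $\opL$, then $e^{-az}$ lies in that of $e^{-a\opL}$ for all $a>0$. Thus $z\in[0,\infty)$. The resolvents on $L^1$ and $L^2$ are consistent for $\Re z<0$, hence on all of $\CC\setminus[0,\infty)$ by analytic continuation. Duality and interpolation give \ref{en:spec}.

By \ref{en:qa}, no nonzero function of compact support is an $L^p$ multiplier, so the calculus is not differentiable. By \ref{en:spec}, the functions $E\mapsto(E-z)^{-1}$ with $z\notin\RR$ are $L^p$ multipliers vanishing at infinity. Their poles come arbitrarily close to every point of the spectrum, so $\opL$ is not of holomorphic $L^p$ type.
\end{proof}

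\end{document}
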